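\documentclass[10pt,a4paper]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{notations}[theorem]{Notations}

\newcommand{\ic}{\mathcal{I}}
\newcommand{\oc}{\mathcal{O}}
\newcommand{\hc}{\mathcal{H}}
\newcommand{\lc}{\mathcal{L}}
\newcommand{\ec}{\mathcal{E}}
\newcommand{\Ps}{\mathbb{P}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}

\begin{document}

\title{Noether-Lefschetz components and their codimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $NL_d$ be the Noether-Lefschetz locus of smooth complex surfaces
of degree $d$ in $\Ps^3$. We determine, up to $O(d)$ exceptions, which
integers are codimensions of irreducible components of $NL_d$. Below
the geometric genus there are $\frac{2+\sqrt3}{3}d^{3/2}+O(d)$ missing
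values, and the largest one is $2d^{3/2}+O(d)$.

\bigskip\noindent {\it Keywords}: Noether-Lefschetz locus, Hodge locus,
Monodromy, Hilbert scheme of space curves.

\medskip\noindent {\it MSC2020}\,: 14C22, 14C05, 14D05, 14D07, 14H50.
\end{abstract}

\maketitle

\section{Introduction}

Let $U_d$ be the space of smooth surfaces of degree $d\geq 4$ in
$\Ps^3=\Ps^3(\bC)$. By the theorem of Noether and Lefschetz, the
surfaces of Picard number at least $2$ form a countable union $NL_d$
of proper closed subvarieties of $U_d$. A {\it component} of $NL_d$ is
a maximal irreducible closed subvariety contained in it (so, for
instance, the surfaces containing two lines do not form a component).
The codimension $c$ of a component satisfies
\begin{equation}\label{range}
d-3\leq c\leq p_g:=\binom{d-1}{3},
\end{equation}
and both bounds are attained \cite{Green}, \cite{V1}, \cite{CHM}. The
components with $c=p_g$ are dense in $U_d$, and the remaining ones are
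not \cite{CHM}, \cite{BKU}. Call an integer in the range (\ref{range})
a {\it gap} if it is not the codimension of a component. This paper
deals with the problem of finding the gaps.

Gaps do exist: by a theorem of Voisin \cite{V2}, every integer
strictly between $d-3$ and $2d-7$ is one. Otwinowska \cite{O1},
\cite{O2} proved that the surfaces in a component of codimension at
most $bd$ contain a curve of degree at most $(1+\varepsilon)b$,
provided $d\geq C(\varepsilon)b^8$, and conjectured that a bound
linear in $b$ suffices. Her theorem reaches codimensions of order
$d^{9/8}$. In the opposite direction, Ciliberto and Lopez \cite{CL}
proved that {\it for $d\geq 8$ every integer $c$ with
$\frac92d^{3/2}\leq c\leq p_g$ is the codimension of a component}. As
far as we know, not even the order of magnitude of the last gap has
been determined. We show that the exponent $3/2$ is the right one, and
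we find the optimal constant.

\begin{theorem}\label{thm1}
As $d\to\infty$, the largest gap for $NL_d$ is $2d^{3/2}+O(d)$.
\end{theorem}

\noindent The same method shows how the gaps are distributed below
this threshold.

\begin{theorem}\label{thm2}
Write an integer in the range (\ref{range}) as $c=ed-j$, with
$0\leq j<d$. Apart from $O(d)$ values of $c$, there is a component of
$NL_d$ of codimension $c$ if and only if
$$
j\leq \frac{e^2}{4},\qquad\text{or}\qquad
j\leq \frac{e^2}{3}\ \text{ and }\ j\not\equiv e \pmod 2 .
$$
In particular, the number of gaps is
$\frac{2+\sqrt3}{3}\,d^{3/2}+O(d)$.
\end{theorem}

\noindent We do not list the $O(d)$ exceptional values.

The proof has two steps. In Theorem \ref{thma} we show that every
component of codimension at most $d^2/600$ comes from a component of
the Hilbert scheme of integral space curves. Like Otwinowska, we study
the periods to all orders along the component and conclude by
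monodromy. The degree of the generators of the ideal of a curve is
what limits her range. We avoid it by working with a single, possibly
singular, surface $G=0$. We show that the component contains a whole
linear system $F+GM=0$, and we regard its members as the hyperplane
sections of a threefold with isolated singularities, as Di Gennaro and
Franco do for smooth $G$ in \cite{DGF1}, \cite{DGF2}.

In Theorem \ref{thmb} we then determine, up to $O(e)$ exceptions, the
values of $\dim W+g-1$, where $W$ runs over the relevant components of
the Hilbert scheme of curves of degree $e$, and $g$ is the genus.
Quartic surfaces with a double line supply the values up to $e^2/4$.
Beyond this point almost all values come from smooth cubic surfaces,
and these have a fixed parity.

\section{Preliminaries}

\begin{notations}\label{notone}
(i) We put $R=\bigoplus R_k=\bC[x_0,\dots,x_3]$. For $F\in R_d$ we
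denote by $X_F$ the surface $F=0$, and by $J=J(F)$ the ideal generated
by the partial derivatives of $F$. The hyperplane class is always
denoted by $H$. When convenient, we identify a subvariety of $U_d$ with
its cone in $R_d$.

(ii) Let $\hc_e$ be the open subscheme of the Hilbert scheme of
$\Ps^3$ parametrizing integral curves of degree $e$ whose Zariski
tangent spaces have dimension at most $2$. It is of finite type, and it
contains every integral curve of degree $e$ lying on a smooth surface.
Let $W$ be an irreducible component of $\hc_e$, whose curves have
arithmetic genus $g$. We put
$$
\sigma(W):=\dim W+g-1,
$$
and we denote by $\Lambda_W\subseteq U_d$ the closure of the set of
surfaces containing a curve of $W$.

(iii) Let $\Lambda$ be a component of $NL_d$, and $F\in\Lambda$. By
Baire's Theorem, for each local branch of $\Lambda$ at $F$ there is a
nonzero primitive class $\gamma\in H^2(X_F;\bQ)$ which stays of type
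$(1,1)$ along that branch. Moreover $\Lambda$ is stable under $GL_4$,
so its tangent space $T\subseteq R_d$ at a smooth point contains $J_d$.

(iv) Let $\tau$ be a $3$-cycle in $\Ps^3\setminus X_F$ representing
the tube over the Poincar\'e dual of $\gamma$. The same cycle serves
for all nearby $F$. Let $\Omega$ be a generator of
$H^0(\Ps^3,\omega_{\Ps^3}(4))$. For $m\geq 0$ define a linear form,
depending holomorphically on $F$, by
$$
\lambda_m(A):=\int_\tau\frac{A\,\Omega}{F^{m+1}},
\qquad A\in R_{(m+1)d-4}.
$$
The class $\gamma$ is of type $(1,1)$ on $X_F$ if and only if
$\lambda_0=0$ at $F$ \cite{Griffiths}. Differentiating under the
integral sign in the direction $K\in R_d$ gives
\begin{equation}\label{deriv}
\partial_K\lambda_m(A)=-(m+1)\lambda_{m+1}(KA).
\end{equation}

(v) For a linear form $\mu$ on $R_k$ and $0\leq i\leq k$, put
$I(\mu)_i:=\{A\in R_i\,:\,\mu(AR_{k-i})=0\}$.

(vi) We use two results of Di Gennaro and Franco. Let $Q$ be an
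integral nondegenerate projective threefold with isolated
singularities, and let $X$ be a general hyperplane section. Then
$H^2(X;\bQ)=I\oplus V$, where $I$ is the space of invariants for the
monodromy of the hyperplane sections, and $V$ is zero or an irreducible
representation (\cite{DGF1}, Theorem 3.1 and Corollary 3.7).

Next, let $C\in\hc_e$, with $\ic_C(d-1)$ globally generated. A general
surface of degree $d\geq4$ containing $C$ is smooth \cite{KA}, and the
N\'eron-Severi group of a very general one is generated by $H$ and $C$
(\cite{DGF2}, Theorem 1.1; for smooth $C$ see \cite{Lopez}).
\end{notations}

\begin{lemma}\label{algebra}
Let $X_F$ be smooth, and let $T\subseteq R_d$ be a subspace of
codimension $c$ containing $J_d$.

(a) If $\mu$ is a linear form on $R_k$ vanishing on $TR_{k-d}$, and
$0\leq i\leq k-d$, then $I(\mu)_i$ has codimension at most $c(k/d)^3$
in $R_i$.

(b) If a subspace of $R_i$ has codimension less than $\binom{i+2}{2}$,
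then its base locus contains no surface, and no integral curve of
degree greater than $i$.

(c) If $u\geq 1$ is an integer with $u^2\geq 54c$, and
$2u+2d-6<k\leq 3d$, then $TR_{k-d}=R_k$.
\end{lemma}

\begin{proof}
(a) Let $h$ be the Hilbert function of $R/(T)$. We have the standard
inequality $(n+1)h(n+1)\leq(n+4)h(n)$. Indeed, consider the monomials
outside an initial ideal of $(T)$, and let each such monomial $x^a$ of
degree $n+1$ give weight $a_l$ to $x^a/x_l$. It gives $n+1$ in total,
and a monomial of degree $n$ receives at most $n+4$. Hence for
$n\geq d$ we have
$h(n)\leq c\binom{n+3}{3}/\binom{d+3}{3}\leq c(n/d)^3$. The codimension
of $I(\mu)_i$ is the rank of the pairing $R_i\times R_{k-i}\to\bC$
defined by $\mu$, and this rank is at most $h(k-i)$.

(b) A surface imposes at least $\dim R_i-\dim R_{i-1}=\binom{i+2}{2}$
conditions on $R_i$. So does an integral curve of degree greater than
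$i$, because no nonzero ternary form of degree $i$ vanishes on its
general plane projection.

(c) Let $\mu$ be a linear form on $R_k$ vanishing on $TR_{k-d}$, hence
on $J_k$. By (a), $I(\mu)_u$ has codimension at most
$27c<\binom{u+2}{2}$, so by (b) it has no fixed surface. Since
$J_{d-1}$ has no base points, two general elements of $I(\mu)_u$ and
two general elements of $J_{d-1}$ form a regular sequence. The ideal
they generate contains all forms of degree greater than
$2(u-1)+2(d-2)$. Therefore $\mu=0$.
\end{proof}

\begin{lemma}\label{support}
Let $X=X_F$ be smooth of degree $d\geq 4$, and let $G\in R_s$ be
nonzero, with $0<s<d$. Suppose that $\gamma\in H^2(X;\bQ)$ stays of
type $(1,1)$ on $X_{F+GM}$ for all small $M\in R_{d-s}$. Then $\gamma$
is a rational combination of the classes of the irreducible components
of $X\cap\{G=0\}$.
\end{lemma}

\begin{proof}
Embed $\Ps(1,1,1,1,d-s)$, with coordinates $x_0,\dots,x_3,w$, by the
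forms of degree $d-s$, and put
$$
Q:=\{F+wG=0\}.
$$
This threefold is nondegenerate, and it is integral because $F$ and $G$
are coprime. Its hyperplane section $w=M$ is $X_{F+GM}$. In particular
$X$ is a smooth ample Cartier divisor on $Q$. So $Q$ is smooth along
$X$, and has isolated singularities. Let $H^2(X;\bQ)=I\oplus V$ be as
in Notations \ref{notone}, (vi), and let $\widetilde Q\to Q$ be a
resolution which is an isomorphism over the smooth locus. We apply
Deligne's invariant cycle theorem (\cite{Deligne}, 4.1.1) to the
universal hyperplane section, which is a projective bundle over
$\widetilde Q$. It shows that $I$ is the image of
$H^2(\widetilde Q;\bQ)$.

The open set $Q^\circ:=Q\setminus\{G=0\}$ is isomorphic to
$\Ps^3\setminus\{G=0\}$. Hence $\widetilde Q$ is rational, and
$H^2(\widetilde Q;\bQ)$ is spanned by divisors. As $Q^\circ$ has finite
Picard group, the divisors in $\widetilde Q\setminus Q^\circ$ suffice.
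So $I$ is spanned by divisors supported on $X\cap\{G=0\}$.

Let $N\subseteq H^2(X;\bQ)$ be the space of all classes satisfying the
hypothesis of the lemma. By analytic continuation they stay of type
$(1,1)$ along every path of smooth surfaces $X_{F+GM}$. These surfaces
form a Zariski open set of hyperplane sections, so $N$ is stable under
monodromy. Since $N\supseteq I$, either $N=I$ or $N=H^2(X;\bQ)$. The
second case is impossible because $h^{2,0}(X)>0$.
\end{proof}

Part (a) of the next theorem is the usual way of producing components
(compare \cite{CHM}, \cite{CL}). Part (b) is a converse to it.

\begin{theorem}\label{thma}
Let $d\geq 4$.

(a) If $W$ is an irreducible component of $\hc_e$ and $e\leq d-2$, then
$\Lambda_W$ is a component of $NL_d$, of codimension $ed-\sigma(W)$.

(b) Every component of $NL_d$ of codimension $c\leq d^2/600$ is of this
form, with $e\leq\lceil 4\sqrt c\,\rceil$.
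\end{theorem}

\begin{proof}
(a) An integral curve $C\subset\Ps^3$ of degree $e$ is either plane or
$(e-1)$-regular \cite{GLP}. In both cases $\ic_C(e)$ is globally
generated, and $H^1(\ic_C(k))=H^1(\oc_C(k))=0$ for $k\geq e-2$. So the
pairs $(C,X)$, with $C\in W$ and $X\supset C$ of degree $d$, form a
projective bundle over $W$, whose fibres have codimension $ed+1-g$ in
$|\oc_{\Ps^3}(d)|$. The general such $X$ is smooth, and on a smooth $X$
$$
C^2=2g-2-(d-4)e\leq e(e+1-d)<0.
$$
Hence $X\in NL_d$, and $C$ does not move on $X$. Thus $\Lambda_W$ is an
irreducible subvariety of $NL_d$ of codimension $ed+1-g-\dim W$.

Let $\Lambda\supseteq\Lambda_W$ be a component of $NL_d$. Choose
$C\in W$ lying on no other component of $\hc_e$, and a very general
$X\supset C$. By Notations \ref{notone}, (iii) and (vi), the class of
$C$ stays of type $(1,1)$ along a branch of $\Lambda$ at $X$. So
$\oc_X(C)$ extends along that branch. The section defining $C$ extends
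too, because $H^1(\oc_X(C))$ is dual to $H^1(\ic_C(d-4))=0$. Therefore
the surfaces of the branch near $X$ contain curves of $W$, and
$\Lambda=\Lambda_W$.

\smallskip
(b) Let $\Lambda$ be a component of codimension $c\leq d^2/600$. By
(\ref{range}) we have $d\geq 597$. Put
$$
t:=\lceil4\sqrt c\,\rceil\leq \frac d6+1,\qquad
u:=\lceil\sqrt{54c}\,\rceil\leq\frac{3d}{10}+1,\qquad s:=t+1,
$$
and $k_m:=d-4+m(d-s)$. Then $3d\geq k_2\geq\frac83d-8>2u+2d-6$. By Lemma
\ref{algebra}, (c), the tangent space $T$ at any smooth point of
$\Lambda$ satisfies
\begin{equation}\label{fill}
TR_{k-d}=R_k\qquad\text{for all }k\geq k_2.
\end{equation}

Take a small ball $B$ in the smooth locus of $\Lambda$, and a nonzero
primitive rational class $\gamma$ of type $(1,1)$ along $B$. Since
$\lambda_0=0$ on $B$, formula (\ref{deriv}) shows that $\lambda_1$
vanishes on $TR_{d-4}$. By Lemma \ref{algebra}, (a), the space
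$P_F:=I(\lambda_1)_t$ has codimension at most $8c<\binom{t+2}{2}$ in
$R_t$. After replacing $B$ by a smaller ball, the spaces $P_F$ form a
holomorphic vector bundle.

Fix $F\in B$ and a general $G\in R_1P_F\subseteq R_s$. Extend $G$ to a
holomorphic function on $B$ with $G(F')\in R_1P_{F'}$. We claim that
\begin{equation}\label{allorders}
\lambda_m(G^mR_{k_m})=0\quad\text{on $B$, for all }m\geq 0.
\end{equation}
This holds for $m=0$ and $m=1$ by construction. Assume it for some
$m\geq1$, and let $A\in R_{k_m-s}=R_{k_{m+1}-d}$. Then
$\lambda_m(G^{m+1}A)$ vanishes identically on $B$. As in (\cite{O2},
Proposition 1), we differentiate in a direction $K\in T$, and get
$$
\lambda_{m+1}(G^{m+1}KA)=\lambda_m\big(G^m(\partial_KG)A\big)=0.
$$
By (\ref{fill}) the products $KA$ span $R_{k_{m+1}}$. This proves
(\ref{allorders}).

For $A\in R_{d-4}$ and small $M\in R_{d-s}$ we deduce, at the point
$F$,
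$$
\int_\tau\frac{A\,\Omega}{F+GM}
=\sum_{m\geq0}(-1)^m\lambda_m(G^mM^mA)=0.
$$
So Lemma \ref{support} applies. As $\gamma$ is not a multiple of $H$,
the curve $X_F\cap\{G=0\}$ is reducible. Let $Z$ be the base locus of
$P_F$. By Lemma \ref{algebra}, (b), it contains no surface. The system
$R_1P_F$ embeds $X_F\setminus Z$, so by Bertini's Theorem
$(X_F\cap\{G=0\})\setminus Z$ is irreducible. Hence $X_F\cap Z$
contains an integral curve, and its degree is at most $t$ by Lemma
\ref{algebra}, (b).

Thus $B$ is covered by the finitely many $\Lambda_W$ with $e\leq t$.
One of them contains $\Lambda$, and so is equal to it.
\end{proof}

\section{Proof of the announced results}

In view of Theorem \ref{thma}, it remains to find the possible values
of $\sigma(W)$.

\begin{notations}\label{nottwo}
(i) Let $\Sigma_e$ be the set of the numbers $\sigma(W)$, where $W$
runs over the irreducible components of $\hc_e$. Let $\Pi_e$ be the set
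of integers $j\geq0$ such that either $j\leq e^2/4$, or $j\leq e^2/3$
and $j\not\equiv e\pmod 2$. All constants implied by $O(\cdot)$ are
absolute.

(ii) Put $n_s:=\dim|\oc_{\Ps^3}(s)|=\binom{s+3}{3}-1$. We denote by
$s(W)$ the least degree of a surface containing the general curve of
$W$. Such a surface is integral, and it is unique if $e>s(W)^2$.

(iii) We recall Halphen's bound (\cite{GP1}, \cite{Harris}; see also
\cite{MS}, Theorem 1.1). If an integral curve of degree $e>k(k-1)$ and
arithmetic genus $g$ lies on no surface of degree less than $k$, then
\begin{equation}\label{halphen}
2g-2\leq \frac{e^2}{k}+(k-4)e.
\end{equation}

(iv) A curve $C\in\hc_e$ is a local complete intersection. Its normal
sheaf $N_C$ is locally free, and $\chi(N_C)=4e$. If $C$ lies on a
surface $S$ of degree $s$, we put $N_{C/S}:=\ker(N_C\to\oc_C(s))$. Then
$H^0(N_{C/S})$ is the tangent space at $C$ to the Hilbert scheme of
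$S$.
\end{notations}

Estimates like the following are well known for smooth curves (compare
\cite{Kleppe}, \cite{Chen}).

\begin{lemma}\label{dimension}
(a) Let $C\in\hc_e$ lie on a surface $S$ of degree $s$, whose partial
derivatives cut on $C$ a scheme of finite length $\kappa$. Then
$$
h^0(N_{C/S})\leq\max\{g,\ g-1+(4-s)e+\kappa\}.
$$

(b) Let $W$ be a component of $\hc_e$, and $s=s(W)$. Then
$\dim W\leq n_s+g-1+3e$. If $e>s^2$, then also
$\dim W\geq n_s+g-1+(4-s)e$.

(c) Suppose $e>9$ and $s\in\{2,3\}$, and that the general curve of $W$
lies on a normal surface $S$ of degree $s$. Then
$\dim W=n_s+g-1+(4-s)e$, and $S$ is smooth.
\end{lemma}

\begin{proof}
(a) The cokernel of $N_C\to\oc_C(s)$ has length $\kappa$. So $N_{C/S}$
is torsion free of rank one, with Euler characteristic
$g-1+(4-s)e+\kappa$. If $H^1(N_{C/S})\neq0$, then by duality $N_{C/S}$
embeds in $\omega_C$, and $h^0(N_{C/S})\leq g$.

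(b) Let $C\in W$ be general, and let $S\supset C$ have degree $s$. By
the minimality of $s$, some partial derivative of $S$ does not vanish
on $C$. Hence $\kappa\leq(s-1)e$, and the upper bound follows from (a).

Let $\mathcal C$ be the conormal sheaf of $C$ in $S$. Since $C$ is
reduced and $S$ is smooth at its generic point, the relative Hilbert
scheme of the universal surface of degree $s$ has dimension at least
$$
n_s+\dim\mathrm{Hom}(\mathcal C,\oc_C)
-\dim\mathrm{Ext}^1(\mathcal C,\oc_C)
$$
at $(C,S)$ (\cite{Kollar}, I.2.13--I.2.15). We have a resolution
$0\to\oc_C(-s)\to N_C^\vee\to\mathcal C\to0$, and the map
$H^1(N_C)\to H^1(\oc_C(s))$ is onto. So this number is
$n_s+\chi(N_C)-\chi(\oc_C(s))=n_s+g-1+(4-s)e$. When $e>s^2$, the
relative Hilbert scheme maps injectively to $W$ near $(C,S)$.

(c) Dualizing $0\to\ic_{C,S}\to\oc_S\to\oc_C\to 0$ gives an exact
sequence
$$
0\to\oc_S\to\oc_S(C)\to\omega_C(4-s)\to0.
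$$
So the linear system of the Weil divisor $C$ has dimension
$g-1+(4-s)e$. The curves of $W$ lying on $S$ therefore form a family of
dimension at most $q+g-1+(4-s)e$, where $q$ is the irregularity of a
resolution of $S$. Now $S$ is rational, unless it is a cone over a
smooth plane cubic. These cones have $q=1$, and depend on $12<n_3-1$
parameters. The other singular surfaces depend on fewer than $n_s$
parameters. Comparison with the lower bound in (b) gives both claims.
\end{proof}

The next construction uses the surface, and the reduction to sums of
squares, of Gruson and Peskine \cite{GP2}. Azziz \cite{Azziz} found
components whose general curve lies on such a surface, for genera
larger than about $e^2/16$. We need smaller genera as well, and we have
to prescribe $\sigma(W)$ instead of the genus.

\begin{lemma}\label{quartic}
Every integer $j$ with $36e\leq j\leq e^2/4-5e$ belongs to $\Sigma_e$.
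\end{lemma}

\begin{proof}
We may assume $e\geq164$. Let $Y$ be the blowing-up of $\Ps^2$ at nine
very general points, with the usual basis $\ell,E_1,\dots,E_9$ of its
Picard group. The only integral curves of negative self-intersection on
$Y$ are $(-1)$-curves. Let $\Delta\in|-K_Y|$ be the smooth cubic
through the nine points, and put $\Phi:=\ell-E_1$ and $H:=\Delta+\Phi$.
Then $H^2=4$ and $H\cdot\Delta=2$. The system $|H|$ defines a finite
birational map $\nu$ onto a quartic $S\subset\Ps^3$. It sends $\Delta$
two-to-one onto the double line of $S$, is an isomorphism elsewhere,
and is an immersion outside finitely many points \cite{GP2}.

\smallskip
{\it Step 1. Put $e_0:=e-72$. For every integer $n$ with
$4\leq n\leq(e_0-9)^2/4$ there is a nef class $D$ with $D\cdot H=e_0$
and $D^2=n$.}

Choose $v\equiv n\pmod2$ with $\sqrt n-2<v\leq\sqrt n$, and put
$u:=e_0-v$. Then $v\geq1$ and $u\geq v+9$, so
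$$
r:=uv-n>v(v+9)-(v+2)^2\geq1.
$$
We can write $r=\sum_{i=2}^9\alpha_i^2$, with
$\alpha_i\in\frac u2+\bZ$ and $\sum\alpha_i\equiv u+v\pmod2$. For even
$u$ this follows from the four squares theorem, since
$\sum\alpha_i\equiv r\equiv v$. For odd $u$ the number $r$ is even, so
$4r-5$ is a sum of three odd squares, and $4r$ is a sum of eight.
Changing the sign of one $\alpha_i$ then adjusts the parity. Put
$$
b:=\tfrac12\Big(u+v-\sum\alpha_i\Big),\qquad
D:=(u+b)\ell-bE_1-\sum_{i=2}^9\Big(\frac u2-\alpha_i\Big)E_i.
$$
Then $D\cdot\Phi=u$, $D\cdot\Delta=v$ and $D^2=uv-r=n$. By Riemann-Roch
$D$ is effective. If $E$ is a $(-1)$-curve then $(D-vE)\cdot\Delta=0$,
so $(D-vE)^2\leq0$ by the Hodge Index Theorem. This gives
$2v\,D\cdot E\geq n-v^2\geq0$. Hence $D$ is nef.

\smallskip
{\it Step 2. A family of smooth curves.}

The class $D+18H$ is very ample by Reider's Theorem \cite{Reider},
because $D+18H-K_Y$ has square at least $10$ and degree at least $3$ on
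every curve. So a general $C\in|D+18H|$ is smooth and connected, avoids
the points where $\nu$ is not an immersion, and contains no two points
of $\Delta$ with the same image. Thus $\nu$ embeds $C$ as a curve of
degree $e$. Put $m:=C\cdot\Delta=v+36\geq37$. Then $2g-2=C^2-m$, and
$\dim|C|=g-1+m$. Since $\nu$ is an immersion along $C$, we have
$N_{C/S}=\oc_C(C)$, and so $h^0(N_{C/S})=g-1+m$.

Now vary the nine points, the projective coordinates of $\Ps^3$, and the
member of $|C|$. The space curve determines $S$, hence its
normalization $Y$. In turn $Y$ determines the nine points up to $PGL_3$
and countably many choices. We obtain an irreducible family in $\hc_e$,
passing through $C$, of dimension
$$
18+15-8+(g-1+m)=g+m+24.
$$
Let $W$ be a component of $\hc_e$ containing it.

\smallskip
{\it Step 3. We have $\dim W=g+m+24$.}

As $C-6H$ is ample, Kodaira vanishing gives
$h^0(\oc_C(6))=h^0(\oc_Y(6H))=79$. Since $\dim R_6=84$, a general
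$C'\in W$ has $h^0(\ic_{C'}(6))\geq5$. Let $S'\supset C'$ be a surface
of least degree $s$. Since $e>36$, every sextic through $C'$ contains
$S'$. So $\binom{9-s}{3}\geq5$, that is $s\leq4$. As $C$ lies on no
cubic, we have $s=4$. As $S$ is the only quartic through $C$, the pair
$(C',S')$ specializes to $(C,S)$.

If $S'$ were normal, its partial derivatives would define a scheme of
length at most $27$. Lemma \ref{dimension}, (a), would then give
$\dim W\leq34+g+26<g+m+24$, which is false. So $S'$ is singular along a
curve. A general plane section of $S$ has geometric genus $2$, hence
that of $S'$ has geometric genus at least $2$, and at most one singular
point. It follows that $S'$ is singular along a line. Such quartics
depend on $4+21=25$ parameters. By semicontinuity of the fibre
dimension, $\dim W\leq25+h^0(N_{C/S})=g+m+24$.

\smallskip
We conclude that $\sigma(W)=2g+m+23=C^2+25=n+36e-1271$. As $n$ runs
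from $4$ to $(e-81)^2/4$, these values cover the stated interval.
\end{proof}

\begin{lemma}\label{ruled}
On the components $W$ with $s(W)=3$ whose general curve lies on a
nonnormal cubic, $\sigma$ takes only $O(e)$ values.
\end{lemma}

\begin{proof}
Assume $e>9$. Let $C\in W$ be general, and let $S$ be the cubic
containing it. Then $S$ is singular along a line $L=\{x_0=x_1=0\}$, and
has an equation $x_2A_2+x_3A_3+A=0$, where $A_2,A_3,A$ are forms in
$x_0,x_1$ of degrees $2,2,3$ with no common zero.

Suppose first that $A_2$ and $A_3$ are linearly dependent. Then $S$ is
a cone over a rational cubic, and its normalization is $\Ps(1,1,3)$.
The curve $C$ is the birational image of a curve of weighted degree
$e$. Therefore $g\geq h^0(\oc_{\Ps(1,1,3)}(e-5))=e^2/6+O(e)$. By
(\ref{halphen}) and Lemma \ref{dimension}, (b), we get
$\sigma(W)=e^2/3+O(e)$. This leaves $O(e)$ values.

Now suppose that $A_2$ and $A_3$ are independent. The strict transform
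$Y$ of $S$ in $Bl_L(\Ps^3)$ is a $\Ps^1$-bundle over $\Ps^1$, and the
map $\nu:Y\to S$ is finite. The inverse image of $L$ is the curve
$\Gamma=\{x_2A_2+x_3A_3=0\}\subset\Ps^1\times L$, which is flat of
degree $2$ over $L$. We have $K_Y=-H-\Gamma$, and $H-\Gamma$ is the
class of a fibre of $Y$. The natural surjection
\begin{equation}\label{conductor}
\nu_*\oc_Y/\oc_S\to\nu_*\oc_\Gamma/\oc_L
\end{equation}
is an isomorphism, because both sides have Hilbert polynomial
$k\mapsto k$.

Let $\widetilde C\subset Y$ be any integral curve with
$\widetilde C\cdot H=e$, defined by a section $f$ of a line bundle
$\lc$. By adjunction $\lc$ is nef. Since
$0\leq\lc\cdot(H-\Gamma)\leq e$, there are at most $e+1$ possibilities
for $\lc$. (Here $Y\cong\mathbb F_1$, so the numerical data do not
depend on $S$.) Regard $f|_\Gamma$ as a nonzero section of the rank two
bundle
$$
\ec:=\nu_*(\lc|_\Gamma)\cong\oc_L(a)\oplus\oc_L(b),\qquad a\leq b,
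$$
and let $\delta$ be the length of its zero scheme. Locally on $L$ write
$\nu_*\oc_\Gamma=\oc_L\oplus\oc_Ly$ and $f|_\Gamma=f_0+f_1y$. By
(\ref{conductor}),
\begin{equation}\label{delta}
\nu_*\oc_{\widetilde C}/\oc_{\nu(\widetilde C)}\cong
\nu_*\oc_\Gamma/(\oc_L+f\,\nu_*\oc_\Gamma)\cong\oc_L/(f_0,f_1).
\end{equation}
Hence $\nu(\widetilde C)$ has arithmetic genus $p_a(\lc)+\delta$.

Let $V_\delta\subseteq|\lc|$ be the set of integral members with a
given $\delta$, and assume it is not empty. The sections of $\ec$ with
exactly $\delta$ zeros form an irreducible variety of dimension
$\delta+h^0(\ec(-\delta))$. The map $H^0(\lc)\to H^0(\ec)$ is onto,
since $H^1(\lc(-\Gamma))=H^1(\lc(K_Y+H))=0$. So $V_\delta$ is
irreducible, and
$$
\dim V_\delta+\delta=\dim|\lc|-h^0(\ec)+h^0(\ec(-\delta))+2\delta.
$$
As $\ec(-\delta)$ has a nowhere vanishing section, either
$\delta\leq a$ or $\delta=b$. In the first case the right-hand side is
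$\dim|\lc|$. In the second it depends only on $\lc$ and on the double
cover $\Gamma\to L$. There are two such covers up to isomorphism,
according to whether $A_2$ and $A_3$ have a common zero. So
$\dim V_\delta+\delta$ takes at most three values for each class $\lc$.

The sheaves (\ref{delta}) have constant length on the reduced variety
$V_\delta$. So the curves $\nu(\widetilde C)$ form a flat family, and
$V_\delta$ maps injectively to the Hilbert scheme. Let
$W^\circ\subseteq W$ be the complement of the other components of
$\hc_e$. It is open in the Hilbert scheme. Thus the curves of $W^\circ$
lying on $S$ form a finite union of images of open subsets of varieties
$V_\delta$, with $p_a(\lc)+\delta=g$. Since the cubic $S$ moves in a
family of dimension at most $19$, for one of these we have
$$
\sigma(W)=(\dim V_\delta+\delta)+p_a(\lc)-1+i,\qquad 0\leq i\leq19.
$$
This again leaves $O(e)$ values.
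\end{proof}

\begin{theorem}\label{thmb}
Every $\sigma\in\Sigma_e$ satisfies $0\leq\sigma\leq2e^2+3e$, and the
symmetric difference of $\Sigma_e$ and $\Pi_e$ has $O(e)$ elements.
\end{theorem}

\begin{proof}
Let $W$ be a component of $\hc_e$, let $C\in W$ be general, and put
$s=s(W)$. Clearly $\sigma(W)\geq 0$ and $s\leq e$. From
$\binom{s+2}{3}\leq h^0(\oc_C(s-1))\leq es$ we get
$(s+1)(s+2)\leq6e$. Hence $n_s<e(s+3)$, and Lemma \ref{dimension}, (b),
gives
\begin{equation}\label{crude}
\sigma(W)\leq 2g-2+e(s+6),\qquad s\leq\min\{e,\sqrt{6e}\}.
\end{equation}
Since $2g-2\leq e(e-3)$, the first claim follows. For the second we may
assume $e$ large.

We first count $\Sigma_e\setminus\Pi_e$. If $s\geq5$, then
(\ref{halphen}) with $k=5$ and (\ref{crude}) give
$\sigma(W)\leq e^2/5+O(e^{3/2})\leq e^2/4$. If $s=4$, we get in the
same way $\sigma(W)\leq e^2/4+10e$. If $s=3$ and the cubic is normal,
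then Lemma \ref{dimension}, (c), gives
\begin{equation}\label{cubic}
\sigma(W)=2g+e+17.
\end{equation}
This number is not congruent to $e$ modulo $2$, and by (\ref{halphen})
it is at most $e^2/3+19$. Nonnormal cubics are covered by Lemma
\ref{ruled}. If $s=2$, then by Lemma \ref{dimension}, (c), the quadric
is smooth and $\sigma(W)$ is determined by the bidegree of $C$. Plane
curves give a single value. Hence $\Sigma_e\setminus\Pi_e$ has $O(e)$
elements.

We now count $\Pi_e\setminus\Sigma_e$. By Lemma \ref{quartic} it is
enough to prove that $n+19\in\Sigma_e$ whenever
$$
e^2/4+e<n\leq e^2/3,\qquad n\equiv e\pmod 2.
$$
Let $S$ be a smooth cubic, with the usual basis $\ell,E_1,\dots,E_6$ of
its Picard group. Let $w$ be the integer nearest to $e/3$. Then
$2we-3w^2=\lfloor e^2/3\rfloor\geq n$. As in \cite{GP2}, write
$2we-3w^2-n=\sum_{i=2}^6\alpha_i^2$, with $\alpha_i\in\bZ$. The number
$b:=\frac12(e-w-\sum\alpha_i)$ is an integer, and the class
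$$
D:=(2w+b)\ell-bE_1-\sum_{i=2}^6(w-\alpha_i)E_i
$$
has $D\cdot H=e$ and $D^2=n$. For any line $E\subset S$, the
Cauchy-Schwarz inequality in the negative definite space $H^\perp$
gives
$$
D\cdot E\geq\frac e3-\sqrt{\frac43\Big(\frac{e^2}{3}-n\Big)}>0.
$$
So $D$ is very ample (\cite{Hartshorne}, V.4.11), and $|D|$ contains a
smooth connected curve with $2g-2=n-e>e^2/4$. Let $W$ be a component of
$\hc_e$ containing it. By (\ref{halphen}) with $k=4$, every curve of
$W$ lies on a cubic. For the general one this cubic specializes to $S$,
hence is smooth. By (\ref{cubic}), $\sigma(W)=n+19$.
\end{proof}

Let $\Xi_e$ be the set of the integers $ed-\sigma$, with $\sigma$ in
the symmetric difference of $\Sigma_e$ and $\Pi_e$. By Theorem
\ref{thmb} there is an absolute constant $K$ such that
$\#\Xi_e\leq Ke$.

\begin{lemma}\label{window}
Let $d$ be large, and let $c=ed-j$, with $1\leq e\leq2\sqrt d$ and
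$0\leq j<d$. Assume that $c\notin\Xi_e\cup\dots\cup\Xi_{e+33}$. Then
$c$ is the codimension of a component of $NL_d$ if and only if
$j\in\Pi_e$.
\end{lemma}

\begin{proof}
If $j\in\Pi_e$ then $j\in\Sigma_e$, and Theorem \ref{thma}, (a),
applies. Conversely, suppose that $c$ is the codimension of a
component. Since $c\leq2d^{3/2}\leq d^2/600$, Theorem \ref{thma}, (b),
gives $c=e'd-\sigma$, with $\sigma\in\Sigma_{e'}$ and $e'=O(d^{3/4})$.
By Theorem \ref{thmb} we have $\sigma\leq2e'^2+3e'\leq e'd/2$. Hence
$e'\leq2c/d\leq4\sqrt d$, and so $0\leq\sigma\leq33d$. As
$\sigma=j+(e'-e)d$, we get $e\leq e'\leq e+33$. By our assumption,
$\sigma\in\Pi_{e'}$. If $e'=e$ we are done. Otherwise
$$
j\leq\frac{(e+33)^2}{3}-d\leq\frac{e^2}{4}-\frac{2d}{3}+O(\sqrt d)
\leq\frac{e^2}{4},
$$
and again $j\in\Pi_e$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Let $d$ be large. By Lemma \ref{quartic} and Theorem \ref{thma}, (a),
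for $e\leq d-2$ there is no gap in the interval
$$
[\,ed-e^2/4+5e,\ e(d-36)\,].
$$
If $e\geq2\sqrt d+164$, its left end is at most $(e-1)(d-36)$. So these
intervals cover all integers from $2d^{3/2}+164d$ to $(d-2)(d-36)$. The
last number exceeds $\frac92d^{3/2}$. By the theorem of Ciliberto and
Lopez quoted in the Introduction, every gap is therefore smaller than
$2d^{3/2}+164d$.

For the lower bound, fix an integer $M>306K$, and put
$e:=\lfloor2\sqrt d\rfloor-M$. Then $d-e^2/4\geq M\sqrt d-M^2/4$. So,
for large $d$, there are at least $M\sqrt d/3$ integers $j$ with
$e^2/4<j<d$ and $j\equiv e\pmod2$. None of them lies in $\Pi_e$. On the
other hand, $\Xi_e\cup\dots\cup\Xi_{e+33}$ has at most
$34K(e+33)\leq102K\sqrt d$ elements. By Lemma \ref{window}, one of the
integers $ed-j$ is a gap. It is larger than
$(e-1)d\geq2d^{3/2}-(M+2)d$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
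The condition in the statement says that $j\in\Pi_e$. If $e>2\sqrt d$
it always holds, and by Theorem \ref{thm1} there are only $O(d)$ gaps
with $e>2\sqrt d$. If $e\leq2\sqrt d$, Lemma \ref{window} applies
outside the union of the sets $\Xi_{e'}$ with $e'\leq2\sqrt d+33$,
which has $O(d)$ elements. This proves the first claim.

For a given $e$, the number of integers $0\leq j<d$ outside $\Pi_e$ is
$$
\frac12\max\Big\{d-\frac{e^2}{4},0\Big\}
+\frac12\max\Big\{d-\frac{e^2}{3},0\Big\}+O(1).
$$
Summing over $1\leq e\leq2\sqrt d$ gives
$\frac23d^{3/2}+\frac{\sqrt3}{3}d^{3/2}+O(d)$.
\end{proof}

\end{document}
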